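\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\En}{\mathcal E}
\newcommand{\Cy}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathbf P}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\bPsi}{\boldsymbol\Psi}
\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\Tr}{Tr}
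\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stochastic quantization of LQG]
{Stochastic quantization of Liouville quantum gravity and Weil--Petersson diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Langevin dynamics of Liouville quantum gravity (LQG) on a closed surface of genus at least two, in which the field and the conformal structure evolve together. The results cover the whole subcritical regime $0<\be<2$.
(i) The small scales of the field exert on the conformal structure a friction that diverges like $\log N$ in the cut-off $N$, and whose leading term is the Weil--Petersson metric. After time is accelerated by $\log N$, the conformal structure converges to a Weil--Petersson Brownian motion with a drift given by the Liouville partition function. The limit depends neither on the cut-off function nor on the bare mobility of the metric.
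(ii) For Polyakov's weight on moduli space, the limiting surface never degenerates, and the dynamics samples the full LQG measure of Guillarmou--Rhodes--Vargas (2019).
(iii) The change of time cannot be avoided. Without cut-off, and with a field noise of covariance $\log^a(e-\Delta)$, the coupled Dirichlet form is closable if and only if $a>1$.
This answers a question of Oh--Robert--Tzvetkov--Wang (2020).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stochastic quantization of LQG}
This paper deals with the stochastic quantization of two-dimensional quantum gravity when the conformal structure is itself a dynamical variable. Let $\M$ be a closed, connected, oriented surface of genus at least two. The Liouville action of a field $u$ and a metric $g$ with scalar curvature $\mathcal R_g$ is
\[
S(u,g)=\frac1{4\pi}\int_\M\big\{|\nabla_gu|^2+Q\mathcal R_gu+4\pi\nu e^{\be u}\big\}\,dV_g,
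\qquad Q=\frac2\be+\frac\be2,
\]
where $\nu>0$ and $0<\be<2$ throughout. For a fixed $g$, the measure $e^{-S}Du$ defines Liouville conformal field theory (LCFT). In the theory of gravity of Polyakov, David and Distler--Kawai \cite{Pol,Dav,DK} one also sums over conformal structures. This leads to the \emph{full LQG measure}
\begin{equation}\label{formal}
e^{-S(u,g)-W(g)}\,Du\,Dg,
\end{equation}
where $Dg$ is the Weil--Petersson volume on moduli space and $W$ accounts for the matter and ghost fields. The Parisi--Wu prescription \cite{PW} is to sample \eqref{formal} by the coupled system
\begin{equation}\label{formalSQ}
\partial_tu=-\frac12\frac{\delta S}{\delta u}+\xi,\qquad
\partial_tg=-\frac\kappa2\frac{\delta(S+W)}{\delta g}+\sqrt\kappa\,\dot B.
\end{equation}
Here $\xi$ is a space-time white noise, $B$ is a Brownian motion in the directions of the moduli, and $\kappa>0$ is the mobility of the metric.

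LCFT on closed surfaces was constructed in \cite{DKRV,DRV,GRV}, and Guillarmou, Rhodes and Vargas \cite{GRV} also constructed \eqref{formal}. For a fixed metric, the first equation in \eqref{formalSQ} was solved in part of the subcritical regime by Garban \cite{Gar} on the sphere and the torus, and by Oh, Robert, Tzvetkov and Wang \cite{ORTW} on all closed surfaces. For the massive and weighted exponential models, see \cite{ORW,HKK,Wei}; the last two works reach the $L^1$ regime. Dub\'edat and Shen \cite{DS} constructed the stochastic Ricci flow, in which the conformal factor also determines the mobility. In all these dynamics the conformal class is fixed. The problem of letting it move, as in \eqref{formalSQ}, was posed in \cite[Remark 1.10]{ORTW}, and we know of no earlier result on it. Without noise, \eqref{formalSQ} is a variant of the Teichm\"uller harmonic map flow of Rupflin and Topping \cite{RT}.

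The new difficulty is that free fields of different conformal structures are mutually singular. Accordingly the force $\delta S/\delta g$, which is the stress-energy tensor of $u$, has fluctuations of size $N$ in the presence of a frequency cut-off $N$, and Wick ordering does not reduce them. We shall see that their net effect is a friction of size $\log N$. It freezes the conformal structure on bounded time intervals, and it produces a universal diffusion on the time scale $\log N$.

\subsection{The full LQG measure and its truncation}
Fix an area form $dV$ of total mass $2\pi|\chi(\M)|$, and write $\langle\cdot,\cdot\rangle$ for the pairing in $L^2(dV)$. Let $\Met$ be the set of hyperbolic metrics with area form $dV$, and $\G$ the group of area-preserving diffeomorphisms isotopic to the identity. Then $\T=\Met/\G$ is the Teichm\"uller space, of dimension $n=3|\chi(\M)|$. A tangent vector at $\tau=[g]$ is represented by a unique trace-free and divergence-free symmetric tensor $h$. Its Weil--Petersson norm is the $L^2$ norm of the corresponding Beltrami differential:
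\begin{equation}\label{WPnorm}
\|h\|_\WP^2=\frac18\int_\M|h|_g^2\,dV.
\end{equation}
We write $d\tau$, $\nabla_\WP$ and $\Delta_\WP$ for the associated volume, gradient and Laplacian. The state space is
\[
\X=\big(H^{-2}(\M)\times\Met\big)/\G\simeq H^{-2}(\M)\times\T,
\]
where the identification uses a smooth section $\tau\mapsto g_\tau\in\Met$.

Decompose $u=X+c$, where $c\in\R$ and $X$ has mean zero. Let $G_g$ be the inverse of $-\Delta_g$ on mean-zero functions, and $\mu_g$ the law of the Gaussian free field (GFF) with covariance $2\pi G_g$. Let $\Y_g=\lim_{\eps\to0}\eps^{\be^2/2}e^{\be X_\eps}dV$ be its Gaussian multiplicative chaos (GMC), defined by circle averages. With $q=Q|\chi(\M)|/\be$, the law of the Liouville field and its partition function are, up to constants,
\[
d\rho_g\propto e^{\be qc-\nu e^{\be c}\Y_g(\M)}\,d\mu_g(X)\,dc,\qquad
Z(g)=({\det}'\Delta_g)^{-1/2}\,\E\big[\Y_g(\M)^{-q}\big];
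\]
see \cite{GRV}. We normalize $\rho_g$ to be a probability measure and set $\rho_\tau=\rho_{g_\tau}$. The function $Z$ is smooth on $\T$ (Lemma \ref{LEM:Z}). For $W\in C^\infty(\T)$, the meaning of \eqref{formal} is the measure
\[
\brho(du,d\tau)=\rho_\tau(du)\,Z(\tau)e^{-W(\tau)}\,d\tau\qquad\text{on }\X.
\]
The choice made in \cite{GRV} is \emph{Polyakov's weight}
\begin{equation}\label{Polyakov}
e^{-W}=Z_{\mathrm{Sel}}(2)\,({\det}'\Delta_g)^{-c_M/2},\qquad c_M=25-6Q^2<1,
\end{equation}
where $Z_{\mathrm{Sel}}$ is the Selberg zeta function of $g$.

Truncating only the exponential, as in \cite{ORTW}, leaves the force on $g$ undefined, so we use the same smoothing operator in the kinetic term. Fix a real Schwartz function $\psi$ with $\psi(0)=1$, $\psi'(0)=-1$ and $\psi<1$ on $(0,\infty)$, for instance $\psi(x)=e^{-x}$ for $x\ge0$. For $N\ge2$, set
\[
\PP_N=\psi(-N^{-2}\Delta_g),\qquad \Lambda_N=N^2(1-\PP_N).
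\]
Like a lattice Laplacian, $\Lambda_N$ is a bounded approximation of $-\Delta_g$. The truncated action is
\begin{equation}\label{SN}
S_N(u,g)=\frac1{4\pi}\langle u,\Lambda_Nu\rangle-\frac Q{2\pi}\int_\M u\,dV+\nu c_\psi N^{-\be^2/2}\int_\M e^{\be\PP_Nu}\,dV,
\end{equation}
where the constant $c_\psi>0$ is fixed in Lemma \ref{LEM:GMC}. This action is invariant under area-preserving diffeomorphisms, and it contains no counterterm depending on $g$.

Let $\gamma_N$ be the law of the white noise with covariance $2\pi N^{-2}$, which does not depend on $g$. The function $U_N=S_N-\frac{N^2}{4\pi}\langle u,u\rangle$ extends smoothly to $u\in H^{-2}$. The truncated Gibbs measure is the probability measure $d\rho_{N,g}\propto e^{-U_N}d\gamma_N$. It converges weakly to $\rho_g$ (Lemma \ref{LEM:rho}).

\subsection{Coupled dynamics and convergence to the measure}
Let $e_1,\dots,e_n$ be a smooth orthonormal frame on $\T$. Let $h_i(g)$ be the tensor representing $e_i$, and $D_i$ the derivative in the direction $h_i$ at fixed $u$. The system \eqref{formalSQ} for the action $S_N$ reads
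\begin{equation}\label{SQ}
\left\{
\begin{aligned}
&\partial_tu_N+\frac1{4\pi}\Lambda_Nu_N-\frac Q{4\pi}+\frac{\nu\be}2c_\psi N^{-\be^2/2}\,\PP_Ne^{\be\PP_Nu_N}=\xi,\\
&dg_N=\sum_{i=1}^nh_i(g_N)\Big(\sqrt\kappa\circ dB^i+\frac\kappa2\big(\dv e_i-e_iW-D_iS_N\big)dt\Big).
\end{aligned}\right.
\end{equation}
The $B^i$ are independent Brownian motions, independent of $\xi$, and all operators refer to the current metric $g_N(t)$. The term $\dv e_i$ makes the law of the solution independent of the frame. The force $D_iS_N=D_iU_N$ is a truncation of $-\frac1{4\pi}\int h_i(\nabla_gu,\nabla_gu)dV$.

We take $g_N(0)=g_{\tau_0}$, where $\tau_0$ has an arbitrary law that is absolutely continuous with respect to $d\tau$. Given $\tau_0$, we take $u_N(0)$ with law $\rho_{N,g_N(0)}$. These data are independent of the noises. A functional of a path on a time interval is set to zero if the path explodes in that interval. Our main result is the following.

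\begin{theorem}\label{THM:main}
Let $0<\be<2$, $\nu,\kappa>0$ and $W\in C^\infty(\T)$. Let $y_N=[u_N,g_N]$ be the projection to $\X$ of the solution of \eqref{SQ}, and set $\tau_N(t)=[g_N(t\log N)]\in\T$. Let $\tau(\cdot)$ be the diffusion on $\T$ started from $\tau_0$ with generator
\begin{equation}\label{gen}
\A=\Delta_\WP+\nabla_\WP\log\big(Ze^{-W}\big)\cdot\nabla_\WP .
\end{equation}
Let $T>0$, and let $\Phi\in C_b(C([0,T];\T))$ vanish on the paths that leave some compact subset of $\T$. Then:

\textup{(i)} $\E[\Phi(\tau_N)]\to\E[\Phi(\tau)]$ as $N\to\infty$;

\textup{(ii)} for $0\le t_1<\dots<t_k\le T$ and $F_1,\dots,F_k\in C_b(\X)$,
\[
\E\Big[\Phi(\tau_N)\prod_{j=1}^kF_j\big(y_N(t_j\log N)\big)\Big]\longrightarrow
\E\Big[\Phi(\tau)\prod_{j=1}^k\int F_j\big(u,\tau(t_j)\big)\,\rho_{\tau(t_j)}(du)\Big].
\]
\end{theorem}

Thus the conformal structure converges in law up to the lifetime of $\tau$. Given its limit, the fields at distinct times become independent Liouville fields. Neither $\kappa$ nor $\psi$ appears in \eqref{gen}. Since $\tau$ is continuous, $[g_N]$ is asymptotically constant on time intervals of length $o(\log N)$.

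The Weil--Petersson metric is incomplete, so for a general $W$ the surface may be pinched in finite time. This does not happen in the physical case.

\begin{theorem}\label{THM:Pol}
Let $0<\be<2$ and let $W$ be given by \eqref{Polyakov}. Then:

\textup{(i)} the diffusion $\tau$ does not explode, and Theorem \ref{THM:main} holds for every bounded continuous $\Phi$;

\textup{(ii)} if $F\in C_b(\X)$ is invariant under the mapping class group $\mathrm{Mod}$, then
\[
\lim_{t\to\infty}\lim_{N\to\infty}\E\big[F(y_N(t\log N))\big]
=\frac{\int_{\T/\mathrm{Mod}}\big(\int F\,d\rho_\tau\big)Ze^{-W}d\tau}{\int_{\T/\mathrm{Mod}}Ze^{-W}d\tau}.
\]
\end{theorem}

The right-hand side is the expectation of $F$ under the full LQG measure. Hence the Parisi--Wu prescription does produce \eqref{formal}.

Our last result shows that the freezing is not an artefact of the truncation, and that white noise fails only by a logarithm. Let $\nabla$ be the $L^2(\M)$-gradient in $u$. Let $\Cy$ be the space of functions $f(\tau,\langle u,\phi_1\rangle,\dots,\langle u,\phi_k\rangle)$ on $H^{-2}\times\T$, where $\phi_j\in C^\infty(\M)$ and $f\in C_b^\infty$ has compact support in $\tau$. For $a\ge0$ and $F\in\Cy$, set
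\[
\En_a(F)=\frac12\int_\X\Big\{\big\langle\nabla F,\log^a(e-\Delta_g)\nabla F\big\rangle+\kappa\sum_i(D_iF)^2\Big\}\,d\brho .
\]
The form $\En_0$ is the Dirichlet form of \eqref{formalSQ}, with no cut-off.

\begin{theorem}\label{THM:clos}
Let $0<\be<2$ and $W\in C^\infty(\T)$. The form $\En_a$ is closable in $L^2(\brho)$ if and only if $a>1$. More precisely:

\textup{(i)} if $a\le1$, every closed non-negative form whose domain contains $\Cy$, and which is bounded on $\Cy$ by a multiple of $\En_a$, vanishes on $C_c^\infty(\T)$;

\textup{(ii)} if $a>1$, the closure of $\En_a$ is the Dirichlet form of a $\brho$-symmetric diffusion on $\X$. Along it, the martingale part of $f(\tau)$ has bracket $\kappa\int|\nabla_\WP f|^2dt$ for every $f\in C_c^\infty(\T)$.
\end{theorem}

In case (i), any associated symmetric process keeps its conformal structure fixed. In case (ii), the field and the conformal structure move on the same time scale.

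\begin{remark}
We work without insertions, as is natural in genus at least two. We do not treat marked points, the critical value $\be=2$, or a deterministic initial conformal structure.
\end{remark}

\subsection{Scheme of the proof}
Let $Z_N(g)$ be the total mass of $e^{-U_N}d\gamma_N$. The adjoints of $\nabla$ and $D_i$ with respect to $e^{-U_N-W}d\gamma_N\,d\tau$ are
\[
\nabla^*v=-\Tr\nabla v+\langle v,\nabla S_N\rangle,\qquad
D_i^*r=-D_ir+(D_iS_N+e_iW-\dv e_i)\,r .
\]
The centred force is $T_i=D_iS_N+e_i\log Z_N$. The key step is an approximate solution of the Poisson equation $\nabla^*\nabla\Upsilon_i=T_i$. Below, $\|\cdot\|_p$ is the norm of $L^p(\rho_{N,g})$, and vector fields are measured in $L^2(\M)$.

\begin{proposition}\label{PROP:key}
Let $\Gamma_N=\frac12\log N$. There are smooth functions $\Upsilon_i,R_i$ on $\X$, and vector fields $v_i$ that are linear and smoothing in $u$, such that
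\begin{equation}\label{Poisson}
\nabla^*\nabla\Upsilon_i=T_i+R_i+\nabla^*v_i,\qquad \int R_i\,d\rho_{N,g}=0 .
\end{equation}
For every $p<\infty$, uniformly in $N$ and locally uniformly on $\T$,
\begin{equation}\label{keybd}
\|D_j\Upsilon_i-\Gamma_N\delta_{ij}\|_p+\|\Upsilon_i\|_p+\|v_i\|_p+\|R_i\|_2\les1,\qquad
\|\nabla\Upsilon_i\|_p\les\Gamma_N^{1/2}.
\end{equation}
\end{proposition}

The first bound identifies the friction with $\Gamma_N$ times the Weil--Petersson metric. It implies that, for a function $f$ on $\T$,
\[
f-\Gamma_N^{-1}\sum_i(e_if)\Upsilon_i
\]
is close to $f$ but hardly depends on $g$ at fixed $u$. In effect, it reads the conformal structure off the field, by averaging over $\log N$ scales. This slow variable is driven by $\xi$ rather than by $B$, which explains why $\kappa$ disappears.

The whole effect of the exponential is contained in $R_i$, which is the integral of a log-correlated field against the GMC. Because $h_i$ is trace-free, this field has a \emph{bounded} covariance with the field in the exponential. This cancellation is what gives every $\be<2$.

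The time averages are estimated in the spirit of Kipnis and Varadhan \cite{KV}, with the forward-backward martingales of Lyons and Zheng \cite{LZ}. The view of friction as a metric on a parameter space comes from statistical physics \cite{SC}, and logarithmic mobilities are familiar from Ginzburg--Landau vortices \cite{JS}.

Section \ref{SEC:back} collects the geometric and pseudo-differential tools. Section \ref{SEC:GMC} contains the estimates on the measure and the proof of Proposition \ref{PROP:key}. The three theorems are proved in Sections \ref{SEC:main}, \ref{SEC:Pol} and \ref{SEC:clos}.

\section{Background material}\label{SEC:back}

Except in Section \ref{SEC:Pol}, implicit constants are uniform in $N$ and in $\tau$ in a compact subset of $\T$. Invariant quantities are estimated at $g=g_\tau$. We fix a smooth function $\vartheta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

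\subsection{Basic tools from Teichm\"uller theory}
We refer to \cite{Tro} for the following facts. The hyperbolic metrics form a trivial principal bundle over the cell $\T$, whose group consists of the diffeomorphisms isotopic to the identity. By Moser's lemma it has a smooth section $g_\tau$ with area form $dV$. Every $g\in\Met$ is then uniquely of the form $\varphi^*g_\tau$ with $\varphi\in\G$, and the projection to $\X$ is $(u,\varphi^*g_\tau)\mapsto(u\circ\varphi^{-1},\tau)$.

We have $e_ig_\tau=h_i(g_\tau)-\mathcal L_{Y_i(\tau)}g_\tau$ for smooth vector fields $Y_i(\tau)$ on $\M$. Taking the trace shows that they are divergence-free. In the coordinates $(\tau,\varphi)$,
\begin{equation}\label{lift}
h_i=\big(e_i(\tau),\,Y_i(\tau)\circ\varphi\big).
\end{equation}
This is a smooth vector field on $\T\times\G^\sigma$, where $\G^\sigma$ is the Hilbert manifold obtained by completing $\G$ in a Sobolev norm of large order $\sigma$ \cite{EM}.

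A function on $\X$ is called \emph{smooth} if it is a smooth function of $(u,\tau,\varphi)\in H^{-2}\times\T\times\G^\sigma$. Examples are $U_N$, the elements of $\Cy$, quadratic forms with smooth kernels, and
\begin{equation}\label{NN}
\NN=\langle u,(1-\Delta_g)^{-2}u\rangle,\qquad\text{which satisfies}\qquad\|\nabla\NN\|_{L^2}^2+|D_i\NN|\les\NN .
\end{equation}

\subsection{Multipliers and their variation with the metric}
Let $\Psi^m$ be the usual class of pseudo-differential operators of order $m$ and type $(1,0)$ on $\M$. We use the functional calculus of \cite{Str}, \cite[Chapter XII]{Tay}. If $\phi$ ranges over a bounded set of symbols of order $m$ on $[0,\infty)$, then $\phi(-\Delta_g)$ is bounded in $\Psi^{2m}$, and its symbol is $\phi(|\xi|_g^2)$ modulo a bounded set of symbols of order $2m-1$. The parametrix in the proof depends smoothly on the metric, so these statements can be differentiated along smooth finite-dimensional families of metrics.

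A family $A=A_{N,g}$ belongs to $\bPsi^m$ if, for every integer $k\ge0$, the operator $N^{-2k}A$ and all its derivatives along such families are bounded in $\Psi^{m-2k}$ uniformly in $N$. So its symbol has order $m$ and decays rapidly for $|\xi|\gg N$. These classes obey the usual rules for products, adjoints and principal symbols. Elements of $\bPsi^{-4}$ have bounded trace.

We have $\PP_N\in\bPsi^0$. Next, $\Lambda_N$ and its derivatives are bounded in $\Psi^2$, and $D_i\Lambda_N=-N^2D_i\PP_N$. Hence $D_i\Lambda_N\in\bPsi^2$. Define the following smooth, rapidly decaying functions on $[0,\infty)$, all equal to $1$ at $0$:
\[
\theta_0(x)=\frac{x\psi(x)}{1-\psi(x)},\qquad
\theta(x)=\frac{-x\psi'(x)}{1-\psi(x)},\qquad
\tilde\psi(x)=\psi(x)\Big(\frac x{1-\psi(x)}\Big)^{1/2}.
\]
On mean-zero functions, $\Lambda_N^{-1}=N^{-2}+G_g\,\theta_0(-N^{-2}\Delta_g)$, and we set $\Lambda_N^{-1}=0$ on constants. Thus multiplication by $\Lambda_N^{-1}$, on either side, maps $\bPsi^m$ to $\bPsi^{m-2}$. Put
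\[
C_N=2\pi\Lambda_N^{-1},\qquad K_N=\PP_NC_N\PP_N\in\bPsi^{-2},\qquad J_i=\tfrac12\Lambda_N^{-1}D_i\Lambda_N\in\bPsi^0 .
\]
The operator $D_i\Lambda_N$ is symmetric and kills constants. Therefore $J_i$ and $J_i^*$ kill constants, and
\begin{equation}\label{DC}
D_iC_N=-2J_iC_N=-2C_NJ_i^* .
\end{equation}
Since $D_i|\xi|_g^2=-h_i(\xi,\xi)$, the principal symbol of $J_i$ for $|\xi|_g\ge1$ is
\begin{equation}\label{symb}
-\frac{h_i(\xi,\xi)}{2|\xi|_g^2}\,\theta\big(N^{-2}|\xi|_g^2\big).
\end{equation}
It is real, so $J_i-J_i^*\in\bPsi^{-1}$.

\begin{lemma}\label{LEM:ker}
Let $A\in\bPsi^{-2}$ have principal symbol $\sigma_A$, and let $d=d_g(x,y)$. The kernel of $A$ satisfies, including on the diagonal,
\[
A(x,y)=\frac1{4\pi^2}\int_{1\le|\xi|_g\le1/d}\sigma_A(x,\xi)\,d\xi+O(1).
\]
\end{lemma}

\begin{proof}
The kernel is bounded away from the diagonal, and symbols of order $-3$ are integrable. So in an area-preserving chart $A(x,y)=\frac1{4\pi^2}\int e^{i(x-y)\cdot\xi}\sigma_A\,d\xi+O(1)$. Cut the integral smoothly into dyadic shells $|\xi|\sim r$. If $rd\ge1$, an integration by parts bounds the shell by $O((rd)^{-1})$. If $rd\le1$, replacing the exponential by $1$ costs $O(rd)$. Both errors sum to $O(1)$.
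\end{proof}

\begin{lemma}\label{LEM:cov}
Let $L_i=\PP_NJ_i-D_i\PP_N\in\bPsi^0$, and let $k_i$ and $l_i$ be the kernels of $L_iC_N\PP_N$ and $L_iC_NL_i^*$. Then:

\textup{(i)} $K_N(x,y)=-\log(d+N^{-1})+O(1)$, and $|\partial_\tau^\alpha K_N(x,y)|\les1$ along $g_\tau$ for $|\alpha|\ge1$;

\textup{(ii)} $|k_i(x,y)|\les1$ and $|l_i(x,y)|\les1+\log_+(1/d)$;

\textup{(iii)} with $E_i=\frac12(J_i+J_i^*)$, we have $\Tr(E_iJ_jC_N)=\Gamma_N\delta_{ij}+O(1)$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{LEM:ker} each time.

(i) The principal symbol of $K_N$ is $\sigma_\tau=2\pi|\xi|_{g_\tau}^{-2}\tilde\psi(N^{-2}|\xi|_{g_\tau}^2)^2$, cut off radially near $\xi=0$. This gives the first claim. As the area form is fixed, $\int\sigma_\tau\,\vartheta(|\xi|_{g_\tau}/r)\,d\xi$ does not depend on $\tau$, for any $r\ge1$. Differentiate this identity. The terms in which a derivative falls on $\vartheta$ live on $|\xi|\sim r$ and are $O(1)$. So $\int_{|\xi|\le r}\partial_\tau^\alpha\sigma_\tau\,d\xi=O(1)$, which is the second claim.

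(ii) The principal symbol of $L_iC_N\PP_N$ is $h_i(\xi,\xi)$ times a radial function. Since $h_i$ is trace-free, it has mean zero on every circle, so $k_i$ is bounded. The bound on $l_i$ holds for every element of $\bPsi^{-2}$.

(iii) The mean of $h_i(\omega,\omega)h_j(\omega,\omega)$ over unit vectors $\omega$ is $\frac14\langle h_i,h_j\rangle_g$. By \eqref{symb},
\[
\Tr(E_iJ_jC_N)=\frac1{16}\int_\M\langle h_i,h_j\rangle_g\,dV\int_1^\infty\frac{\theta(r^2/N^2)^2\,r\,dr}{N^2(1-\psi(r^2/N^2))}+O(1).
\]
The first integral is $8\delta_{ij}$ by \eqref{WPnorm}, and the second is $\log N+O(1)$.
\end{proof}

\subsection{The truncated determinant}

\begin{lemma}\label{LEM:det}
Let ${\det}'(1-\PP_N)$ be the Fredholm determinant on mean-zero functions. Then $e_i\log{\det}'(1-\PP_N)\to e_i\log{\det}'\Delta_g$ locally uniformly on $\T$.
\end{lemma}

\begin{proof}
Let $A=-\Delta_g$ and $\eps=N^{-2}$. For a Schwartz function $\phi$, the local trace expansion reads
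\[
\Tr\phi(tA)=\frac{|\chi(\M)|}{2t}\int_0^\infty\phi+\frac{\chi(\M)}6\phi(0)+O(t),
\]
and it can be differentiated in the metric. Hence $e_i\Tr\phi(tA)=O(t)$ as $t\to0$. Write $\theta(x)=e^{-x}+x\phi'(x)$ on $[0,\infty)$ with $\phi$ Schwartz. Then
\[
e_i\log{\det}'(1-\PP_N)=\Tr\big(\theta(\eps A)\,G_g\,D_iA\big)=-\int_\eps^\infty e_i\Tr e^{-tA}\,\frac{dt}t+e_i\Tr\phi(\eps A).
\]
This tends to $-\int_0^\infty e_i\Tr e^{-tA}\,\frac{dt}t$, which is the variation of the logarithm of the zeta-regularized determinant.
\end{proof}

\section{GMC theory and the LQG measure}\label{SEC:GMC}

\subsection{The truncated measure and its partition function}
In this section $\E$ is the expectation under which $X$ is a centred Gaussian field with covariance $C_N$, and $\E_\rho$ is the expectation under $\rho_{N,g}$. Set
\[
\Y_N=c_\psi N^{-\be^2/2}e^{\be\PP_NX}dV,\qquad\Theta_N=\nu e^{\be c}\Y_N,\qquad z_N=\E\big[\Y_N(\M)^{-q}\big].
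\]
We diagonalize the quadratic part of $U_N$. On the constant mode it cancels the Gaussian density of $\gamma_N$ and leaves $dc$. Hence $\E_\rho[F]$ is proportional to $\int\E[Fe^{\be qc-\Theta_N(\M)}]\,dc$. Changing variables from $c$ to $\Theta_N(\M)$ gives two facts. First,
\begin{equation}\label{ZN}
Z_N=\mathrm{const}_N\cdot{\det}'(1-\PP_N)^{-1/2}z_N .
\end{equation}
Second, under $\rho_{N,g}$ the mass $\Theta_N(\M)$ has the Gamma law of parameter $q$ and is independent of $X$, while $X$ has density $\Y_N(\M)^{-q}/z_N$ with respect to its Gaussian law.

\begin{lemma}\label{LEM:GMC}
There are $p>1$ and $\delta>0$ such that, for every $s>0$ and every ball $\mathbb B_r$ of radius $r\le1$,
\[
\E[\Y_N(\M)]+\E[\Y_N(\M)^{-s}]\les_s1,\qquad\E[\Y_N(\mathbb B_r)^p]\les r^{2+\delta}.
\]
For a suitable $c_\psi$, independent of $g$, the pair $(X,\Y_N(\M))$ converges in law in $H^{-2}\times\R$ to the GFF and its mass $\Y_g(\M)$.
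\end{lemma}

\begin{proof}
The field $\PP_NX$ has covariance $K_N$. By Lemma \ref{LEM:cov}(i), Kahane's convexity inequality compares $\Y_N$ in each chart with an exactly scale-invariant chaos. That chaos has all negative moments. For $1<p<4/\be^2$, its $p$-th moment on $\mathbb B_r$ is $O(r^{2+\delta})$ with $\delta=(p-1)(2-\be^2p/2)$; see \cite[Section 2]{RV}. This proves the bounds.

Realize $X$ as $(-\Delta_g\Lambda_N^{-1})^{1/2}X_g$, with $X_g$ a GFF. Then $X\to X_g$ in $H^{-2}$ and $\PP_NX=\tilde\psi(-N^{-2}\Delta_g)X_g$. The covariances converge off the diagonal, and the masses are uniformly integrable. So the Wick-normalized chaoses converge in probability, by Shamov's approximation theorem \cite{Sha}. By \cite[Lemma 2.10]{ORTW}, $K_N(x,x)-\log N$ converges uniformly to the regular part of $2\pi G_g$ on the diagonal plus a constant depending only on $\psi$. We choose $c_\psi$ to cancel the effect of this constant.
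\end{proof}

\begin{lemma}\label{LEM:rho}
The measures $\rho_{N,g}$ converge weakly to $\rho_g$ on $H^{-2}$. Moreover, for every function $F$ of $X$ and every $s>0$,
\begin{equation}\label{transfer}
\E_\rho|F|\les\E[F^2]^{1/2},\qquad\E_\rho|c|^s\les_s1,\qquad
\E_\rho\iint\log_+\frac1{d_g(x,y)}\,\Theta_N(dx)\Theta_N(dy)\les1 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:GMC} and Jensen's inequality, $z_N\sim1$ and the density of $X$ is bounded in every $L^s$. Since $\be c=\log\Theta_N(\M)-\log(\nu\Y_N(\M))$, the weak convergence and the first two bounds follow. By the independence of $\Theta_N(\M)$ and $X$, the last expectation is at most a constant times
\[
\sum_{r\le1\text{ dyadic}}\E\Big[\Y_N(\M)^{-q-1}\sup_x\Y_N\big(\mathbb B_r(x)\big)\Big].
\]
Covering $\M$ by $O(r^{-2})$ balls and using H\"older's inequality bounds each term by $O(r^{\delta/p})$.
\end{proof}

\begin{lemma}\label{LEM:Z}
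The function $Z$ is smooth and positive, and $e_i\log Z_N\to e_i\log Z$ locally uniformly on $\T$.
\end{lemma}

\begin{proof}
The law of $\Y_N$ depends on $\tau$ only through $K_N$. Consider expressions
\[
\E\Big[\Y_N(\M)^{-q-k}\int_{\M^k}b\,d\Y_N^{\otimes k}\Big],
\]
which are bounded by $z_N\|b\|_{L^\infty}$. By Gaussian interpolation, the $\tau$-derivative of such an expression is a finite linear combination of expressions of the same type. In these, $b$ is replaced by $\partial_\tau b$ or by $b\,\partial_\tau K_N(x_j,x_{j'})$, with at most two new variables. Lemma \ref{LEM:cov}(i) then shows that all derivatives of $z_N$ are bounded uniformly in $N$. Hence the pointwise convergence $z_N\to\E[\Y_g(\M)^{-q}]>0$ holds in $C^\infty_{\mathrm{loc}}$. We conclude by \eqref{ZN} and Lemma \ref{LEM:det}.
\end{proof}

From now on we multiply $Z_N$ by a constant so that $Z_N\to Z$ in $C^1_{\mathrm{loc}}(\T)$.

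\subsection{A uniform Poincar\'e inequality}
Let $\mathcal O\subset\T$ be open and relatively compact. Let $\brho_N$ be the probability measure proportional to $\rho_{N,g_\tau}(du)\,Z_Ne^{-W}\mathbf 1_{\mathcal O}\,d\tau$, and let $\Pi$ be the conditional expectation given $\tau$.

A vector field is \emph{elementary} if, in the coordinates $H^{-2}\times\T$, it is a finite sum $\sum a_j\phi_j$, where $\phi_j\in C^\infty(\M)$ and the $a_j$ are smooth with $a_j$ and $\nabla a_j$ bounded. We also write $\nabla^*$ for the closure in $L^2(\brho_N)$ of the operator $\nabla^*$ on elementary fields. By finite rank approximation, its domain contains the linear smoothing fields, with coefficients smooth in $\tau$.

\begin{lemma}\label{LEM:Poinc}
Every $H\in L^2(\brho_N)$ with $\Pi H=0$ can be written as $H=\nabla^*v$, with $\|v\|_{L^2(\brho_N)}\les\|H\|_{L^2(\brho_N)}$.
\end{lemma}

\begin{proof}
We first show that
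\begin{equation}\label{Poinc}
\mathrm{Var}_{\rho_{N,g}}(F)\les\E_\rho\|\nabla F\|_{L^2}^2
\end{equation}
for smooth $F$ with $F$ and $\nabla F$ bounded. In the exponential in \eqref{SN}, keep only the first $M$ eigenmodes of $u$. By Jensen's inequality, $\Y_N(\M)$ has a positive deterministic lower bound independent of $M$. So the resulting measures converge to $\rho_{N,g}$ in total variation as $M\to\infty$, by dominated convergence. Each of them is the product of a finite-dimensional log-concave measure $\pi$ and a Gaussian measure. As $\Lambda_N\gtrsim1$ on mean-zero functions, the Gaussian factor has a bounded Poincar\'e constant. So does the probability measure $\pi'\propto e^{-c^2}\pi$, which is uniformly log-concave.

By \eqref{transfer}, $\int e^{-c^2}d\pi\ge\delta_0>0$ for large $M$. Hence the total variation distance between $\pi$ and $\pi'$ is at most $1-\delta_0$. By a theorem of E.~Milman \cite[Section 5]{Mil}, the Poincar\'e constants of two log-concave measures at such a distance agree up to a factor depending only on $\delta_0$. Tensorization and the limit $M\to\infty$ give \eqref{Poinc}.

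Now let $F$ be in the domain of the adjoint of $\nabla^*$, that is, let $F$ have a weak gradient in $L^2(\brho_N)$. On $\{\NN\le4k\}$ both $U_N$ and $\nabla U_N$ are bounded. So for almost every $\tau$, the function $\vartheta(\NN/k)F$ belongs to the Sobolev space of the Gaussian measure $\gamma_N$, where smooth cylindrical functions are dense. Multiply the approximations by $\vartheta(\NN/2k)$, apply \eqref{Poinc}, and finally let $k\to\infty$ using \eqref{NN}. This gives $\|F-\Pi F\|_{L^2(\brho_N)}\les\|\nabla F\|_{L^2(\brho_N)}$. The lemma follows from the closed range theorem.
\end{proof}

\subsection{The stress-energy tensor}

\begin{proof}[Proof of Proposition \ref{PROP:key}]
With $E_i$ and $L_i$ as in Lemma \ref{LEM:cov}, we define
\begin{gather*}
\Upsilon_i=\tfrac12\langle X,E_iX\rangle-\tfrac12\Tr(E_iC_N),\qquad v_i=(E_i-J_i)X,\\
R_i=\be\int_\M L_iX\,d\Theta_N-e_i\log z_N .
\end{gather*}

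\noindent\textbf{Step 1: the equation.} We have $\nabla\Upsilon_i=J_iX+v_i$. Since $J_iX$ has mean zero and $\Lambda_NJ_i=\frac12D_i\Lambda_N$,
\begin{align*}
\nabla^*(J_iX)&=-\Tr J_i+\frac1{4\pi}\langle X,(D_i\Lambda_N)X\rangle+\be\int\PP_NJ_iX\,d\Theta_N,\\
D_iS_N&=\frac1{4\pi}\langle X,(D_i\Lambda_N)X\rangle+\be\int(D_i\PP_N)X\,d\Theta_N .
\end{align*}
By \eqref{ZN}, $e_i\log Z_N=-\Tr J_i+e_i\log z_N$. Therefore $\nabla^*(J_iX)=T_i+R_i$, which is the first identity in \eqref{Poisson}.

\smallskip\noindent\textbf{Step 2: the Gaussian terms.} By \eqref{transfer} and Gaussian hypercontractivity, it is enough to bound second moments under $\E$. We have
\[
\E[\Upsilon_i^2]=\tfrac12\Tr\big((E_iC_N)^2\big),\qquad
\E\|v_i\|_{L^2}^2=\Tr\big((E_i-J_i)C_N(E_i-J_i)^*\big).
\]
Both operators are in $\bPsi^{-4}$, so both traces are bounded. By Lemma \ref{LEM:ker}, $\E\|\nabla\Upsilon_i\|_{L^2}^2=\Tr(E_iC_NE_i)\les\log N$. Finally, \eqref{DC} gives
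\begin{equation}\label{DUps}
D_j\Upsilon_i=\Big\{\tfrac12\langle X,(D_jE_i)X\rangle-\tfrac12\Tr\big((D_jE_i)C_N\big)\Big\}+\Tr(E_iJ_jC_N).
\end{equation}
As $D_jE_i\in\bPsi^0$, the term in braces is bounded in the same way as $\Upsilon_i$. The last term is $\Gamma_N\delta_{ij}+O(1)$ by Lemma \ref{LEM:cov}(iii).

\smallskip\noindent\textbf{Step 3: the interaction.} Under $\E$, the field $L_iX$ has covariance $l_i$, and its covariance with $\PP_NX$ is $k_i$. Gaussian integration by parts and Gaussian interpolation give, respectively,
\begin{align*}
\E_\rho\Big[\be\int L_iX\,d\Theta_N\Big]&=\be^2\,\E_\rho\Big[\int k_i(x,x)\,\Theta_N(dx)-\iint k_i\,d\Theta_N^{\otimes2}\Big],\\
e_i\log z_N&=-\frac{\be^2}2\,\E_\rho\Big[\int D_iK_N(x,x)\,\Theta_N(dx)-\iint D_iK_N\,d\Theta_N^{\otimes2}\Big].
\end{align*}
By \eqref{DC}, $k_i(x,y)+k_i(y,x)=-D_iK_N(x,y)$. Hence $\E_\rho R_i=0$.

For the second moment we integrate by parts twice. With
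\[
w(x,y)=k_i(x,x)+k_i(x,y)-\int k_i(x,x')\,\Theta_N(dx'),
\]
we find that $\E_\rho\big[(\int L_iX\,d\Theta_N)^2\big]$ equals
\[
\E_\rho\iint\Big\{l_i(x,y)+\be^2w(x,y)w(y,x)-\be^2\int k_i(x,x')k_i(y,x')\,\Theta_N(dx')\Big\}\Theta_N(dx)\Theta_N(dy).
\]
By Lemma \ref{LEM:cov}(ii), the expression in braces is $O\big(\log_+(1/d)+(1+\Theta_N(\M))^2\big)$. Since $\Theta_N(\M)$ has a fixed Gamma law, \eqref{transfer} gives $\|R_i\|_2\les1$.
\end{proof}

\section{Proof of Theorem \ref{THM:main}}\label{SEC:main}

\subsection{Construction of the dynamics and reversibility}
By \eqref{lift}, the system \eqref{SQ} is a stochastic differential equation with smooth coefficients on the Hilbert manifold $H^{-2}\times\T\times\G^\sigma$. It therefore has a unique maximal solution \cite{Elw}. Its component $\varphi$ is a stochastic flow of smooth vector fields on $\M$ \cite{Kun}. Hence $\varphi$ stays smooth, and the solution continues, as long as $\NN$ is bounded and $\tau$ stays in a compact set. The system is $\G$-equivariant, so its projection to $\X$ is a Markov process.

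Let $\mathcal K\subset\T$ be a compact set such that $\Phi$ vanishes on the paths leaving $\mathcal K$. Choose $\eta\in C_c^\infty(\T;[0,1])$ equal to $1$ on an open set $\mathcal O'\supset\mathcal K$, and let $\mathcal O=\{\eta>0\}$. The \emph{localized system} is obtained by replacing the second equation in \eqref{SQ} with
\[
dg_N=\sum_ih_i\Big(\sqrt\kappa\,\eta\circ dB^i+\frac\kappa2\big[\eta\,e_i\eta+\eta^2(\dv e_i-e_iW-D_iS_N)\big]dt\Big).
\]
It agrees with \eqref{SQ} until $\tau$ leaves $\mathcal O'$, and it keeps $\tau$ in $\mathcal O$. Its generator, and the rate of the bracket of a smooth function $F$, are
\[
\mathbf L_N=-\frac12\nabla^*\nabla-\frac\kappa2\sum_iD_i^*\eta^2D_i,\qquad
|dF|^2=\|\nabla F\|_{L^2}^2+\kappa\eta^2\sum_i(D_iF)^2 .
\]

\begin{lemma}\label{LEM:LZ}
Consider the localized system, with $U_N$ possibly replaced by another smooth function. Let $y$ be the projection of a global solution, and assume that $y$ is stationary and reversible with law $\pi$. Let $F$ and $r$ be smooth, with $r$ supported over $\mathcal O'$, and let $v$ be elementary. Then for $p\ge2$,
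\begin{align}
\E\sup_{t\le T}|F(y_t)-F(y_0)|^p&\le C_pT^{p/2}\int|dF|^p\,d\pi,\label{LZ1}\\
\E\sup_{t\le T}\Big|\int_0^t(\nabla^*v+D_i^*r)(y_s)\,ds\Big|^2&\le CT\int\big(\|v\|_{L^2}^2+\kappa^{-1}r^2\big)\,d\pi,\label{LZ2}
\end{align}
with universal constants.
\end{lemma}

\begin{proof}
Let $\omega=\sum a_j\,db_j$ be a finite sum with $a_j,b_j$ smooth. Put $\omega_0=\sum a_j\nabla b_j$ and $\omega_i=\sum a_jD_ib_j$. By It\^o's formula, the Stratonovich integral $I_t=\sum\int_0^ta_j(y)\circ db_j(y)$ satisfies
\[
I_t=M_t-\frac12\int_0^t\delta\omega(y_s)\,ds,\qquad\delta\omega=\nabla^*\omega_0+\kappa\sum_iD_i^*(\eta^2\omega_i).
\]
Here $M$ is a local martingale whose bracket has rate $\|\omega_0\|_{L^2}^2+\kappa\eta^2\sum\omega_i^2$. The same identity holds for $y_{T-\cdot}$, with a local martingale $\widehat M$. Stratonovich integrals change sign under time reversal, so
\[
2I_t=M_t-(\widehat M_T-\widehat M_{T-t}),\qquad\int_0^t\delta\omega(y_s)\,ds=M_t+(\widehat M_T-\widehat M_{T-t}).
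\]
We now use the Burkholder--Davis--Gundy inequality and stationarity. The choice $\omega=dF$ gives \eqref{LZ1}. For \eqref{LZ2}, take $b_j=\langle u,\phi_j\rangle$ to obtain $\omega_0=v$. Then add terms in which $b_j$ is a coordinate on $\T$, so that $\omega_i=r/\kappa$ and the other horizontal components vanish.
\end{proof}

\begin{proposition}\label{PROP:rev}
Started from $\brho_N$, the localized system has a global solution, and its projection to $\X$ is stationary and reversible.
\end{proposition}

\begin{proof}
\textbf{Step 1: no interaction.} Replace $U_N$ by $0$, and start from the probability measure $\mathbf m\propto\gamma_N\otimes e^{-W}\mathbf 1_{\mathcal O}d\tau$. Then $u$ is a stationary Ornstein--Uhlenbeck process, and $\tau$ is an independent reversible diffusion with generator $\frac\kappa2e^W\dv(e^{-W}\eta^2\nabla_\WP)$. The metric $g=\varphi^*g_\tau$ is the Stratonovich lift of $\tau$ along the $h_i$.

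By the Wong--Zakai approximation, $(\varphi_T^{-1})^*g(T-\cdot)$ is the lift of $\tau(T-\cdot)$ started at $g_{\tau(T)}$. The map $\varphi_T$ preserves $dV$ and is independent of $u$. So, given $\tau$, the process $u(T-\cdot)\circ\varphi_T^{-1}$ has the law of $u$. Hence the projection to $\X$ is reversible on every interval $[0,T]$, and thus stationary.

\smallskip\noindent\textbf{Step 2: bounded interaction.} Replace $U_N$ by $U^k=\vartheta(\NN/k)U_N$. Both $U^k$ and $|dU^k|$ are bounded over $\mathcal O$, so Girsanov's theorem applies. Let $\mathbf L^0$ be the generator in Step 1. By It\^o's formula, the law of the solution started from $e^{-U^k}\mathbf m$ has, with respect to the law in Step 1, the density
\[
\exp\Big\{-\frac12U^k(y_0)-\frac12U^k(y_T)+\int_0^T\Big(\frac12\mathbf L^0U^k-\frac18|dU^k|^2\Big)(y_t)\,dt\Big\}.
\]
This is a function of the projected path which is invariant under time reversal. So the projection is again stationary and reversible.

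\smallskip\noindent\textbf{Step 3: removal of $k$.} Since $e^{-U^k}\le1+e^{-U_N}\in L^1(\mathbf m)$, the normalized initial laws in Step 2 converge to $\brho_N$ in total variation. By \eqref{NN}, $|d\log(1+\NN)|$ is bounded. So \eqref{LZ1} shows that $\sup_{t\le T}\NN(y_t)$ is tight, uniformly in $k$. The systems with $U^k$ and $U_N$ agree until $\NN$ reaches $k$. Thus the latter does not explode, and its law on $[0,T]$ is the total variation limit of the laws in Step 2.
\end{proof}

Let now $y_N$ denote this stationary process, and $P_t$ its semigroup on $L^2(\brho_N)$. By approximation, \eqref{LZ2} holds for every $v$ in the domain of $\nabla^*$. Lemma \ref{LEM:Poinc} then gives
\begin{equation}\label{KV}
\E\sup_{t\le T}\Big|\int_0^tH(y_N(s))\,ds\Big|^2\les T\|H\|_{L^2(\brho_N)}^2\qquad\text{whenever }\Pi H=0 .
\end{equation}
As $P_t$ is self-adjoint, $\langle H,P_tH\rangle_{L^2(\brho_N)}$ is non-increasing in $t$. So the left-hand side of \eqref{KV} is at least $T^2\|P_{T/2}H\|^2_{L^2(\brho_N)}$. In operator norm, this means
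\begin{equation}\label{fast}
\|P_t(1-\Pi)\|=\|(1-\Pi)P_t\|\les t^{-1/2}.
\end{equation}

\subsection{Convergence of the conformal structure}
We keep the stationary localized process, and let $\tau_N(t)$ be the $\T$-component of $y_N(t\log N)$. For $f\in C^\infty(\T)$, write $f_i=e_if$ and
\[
f^N=f-\Gamma_N^{-1}\sum_if_i\Upsilon_i .
\]
Then $\Gamma_N\nabla f^N=-\sum_if_i\nabla\Upsilon_i$, and
\[
r_j:=\Gamma_ND_jf^N=-\sum_if_i\,(D_j\Upsilon_i-\Gamma_N\delta_{ij})-\sum_i(e_jf_i)\Upsilon_i .
\]
By \eqref{keybd}, for every finite $p$,
\begin{equation}\label{slow}
\|r_j\|_{L^p(\brho_N)}\les1,\qquad\big\||df^N|\big\|_{L^p(\brho_N)}\les(\log N)^{-1/2}.
\end{equation}

\smallskip\noindent\textbf{Step 1: tightness.} By \eqref{LZ1}, \eqref{slow} and stationarity,
\[
\E\big|f^N(y_N(t\log N))-f^N(y_N(s\log N))\big|^4\les|t-s|^2 .
\]
So the processes $f^N(y_N(\cdot\,\log N))$ are tight in $C([0,T])$. By \eqref{keybd}, $|d(\Upsilon_i^2)|$ is $O(\log N)$ in $L^2(\brho_N)$. Applying \eqref{LZ1} to $\Upsilon_i^2$ with $p=2$ gives $\E\sup_{t\le T\log N}\Upsilon_i(y_N(t))^4\les_T(\log N)^3$. Consequently
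\begin{equation}\label{close}
\E\sup_{t\le T}\big|f^N(y_N(t\log N))-f(\tau_N(t))\big|^4\les_T(\log N)^{-1}.
\end{equation}
Taking for $f$ the coordinates of $\T\simeq\R^n$, we see that $\tau_N$ is tight in $C([0,T];\T)$.

\smallskip\noindent\textbf{Step 2: identification of the limit.} Let $f\in C_c^\infty(\mathcal O')$, and let $\A_N$ be the operator \eqref{gen} with $Z_N$ in place of $Z$. Since $\Delta_\WP f=\sum_i(e_if_i+f_i\dv e_i)$, the definitions of $D_i^*$ and $T_i$ give
\[
\sum_iD_i^*f_i=\sum_if_iT_i-\A_Nf .
\]
Together with \eqref{Poisson} and $\log N=2\Gamma_N$, this yields the exact identity
\[
(\log N)\,\mathbf L_Nf^N=\sum_if_i\nabla^*\nabla\Upsilon_i-\kappa\sum_iD_i^*r_i=\A_Nf+\mathcal Q_N,
\]
where
\[
\mathcal Q_N=\sum_iD_i^*(f_i-\kappa r_i)+\nabla^*\Big(\sum_if_iv_i\Big)+\sum_if_iR_i .
\]
We estimate the first two terms of $\mathcal Q_N$ by \eqref{LZ2} and the third by \eqref{KV}. In view of \eqref{keybd} and \eqref{slow},
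\[
\E\sup_{t\le T}\Big|\frac1{\log N}\int_0^{t\log N}\mathcal Q_N(y_N(s))\,ds\Big|^2\les\frac T{\log N}.
\]
By Lemma \ref{LEM:Z}, $\A_Nf\to\A f$ uniformly. So It\^o's formula for $f^N$ and \eqref{close} show that
\[
f(\tau_N(t))-f(\tau_N(0))-\int_0^t\A f(\tau_N(s))\,ds
\]
is the sum of a square-integrable martingale and a process that tends to zero in $L^2$.

It follows that every limit point of $\tau_N$ solves the martingale problem for $\A$ on $C_c^\infty(\mathcal O')$, with initial law proportional to $Ze^{-W}\mathbf 1_{\mathcal O}d\tau$. The operator $\A$ is elliptic with smooth coefficients. Hence the limit point has the law of the diffusion generated by $\A$ until it leaves $\mathcal O'$.

\subsection{Convergence of the field}
Let $0\le s_1<\dots<s_m\le T$ and $H_1,\dots,H_m\in C_b(\X)$. By the Markov property,
\[
\E\prod_jH_j(y_N(s_j\log N))=\int H_1P_{(s_2-s_1)\log N}H_2\cdots P_{(s_m-s_{m-1})\log N}H_m\,d\brho_N .
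\]
By \eqref{fast}, we may insert $\Pi$ on both sides of each multiplication operator $H_j$, at a cost $o(1)$. The result depends on $H_j$ only through $\Pi H_j$. So, up to $o(1)$, we may replace each $H_j$ by $\Pi H_j$ on the left-hand side.

By Lemma \ref{LEM:rho}, $\Pi H_j\to\int H_j(u,\cdot)\,\rho_\cdot(du)$ boundedly and pointwise. The variables $\tau_N(s_j)$ have uniformly bounded densities, so we can pass to the limit along any subsequence on which $\tau_N$ converges. Moreover, the laws of
\[
\big(\tau_N,\,y_N(t_1\log N),\dots,y_N(t_k\log N)\big)
\]
are tight, and their limit points are determined by such finite-dimensional expectations. Under each limit point, the fields are therefore conditionally independent given the path, with laws $\rho_{\tau(t_j)}$. As $\Phi$ vanishes on the paths leaving $\mathcal K$, this proves (i) and (ii) for the stationary localized process.

It remains to change the initial law. Let $p_0$ be the density of $\tau_0$, and $p_N$ the density of the $\T$-marginal of $\brho_N$. The original and localized systems agree while $\tau$ is in $\mathcal K$. So the left-hand side in Theorem \ref{THM:main}(ii) equals the stationary localized expectation with the additional weight $(p_0/p_N)(\tau_N(0))$. The functions $p_N$ converge uniformly on $\mathcal O$ to a continuous function that is bounded below. This settles the case of a continuous $p_0$. The general case follows by approximating $p_0$ in $L^1(d\tau)$, which completes the proof of Theorem \ref{THM:main}.\qed

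\section{Proof of Theorem \ref{THM:Pol}}\label{SEC:Pol}

In this section the constants are uniform on all of $\T$, and $\ell=\ell(g)$ is the systole. The behaviour of the GMC on degenerating surfaces was analysed in detail in \cite{GRV}. We need only a rough bound, and we give a short proof of it.

\begin{lemma}\label{LEM:deg}
We have $\sup_{g\in\Met}\E[\Y_g(\M)^{-q}]<\infty$.
\end{lemma}

\begin{proof}
By Bers' theorem \cite[Chapter 5]{Bus}, $\M$ splits into $m=|\chi(\M)|$ pairs of pants $\mathcal P_j$ with geodesic boundaries of bounded length. Each has area $2\pi$, and contains an embedded disc $\mathbb B_j$ of a fixed radius $r_0$.

These pants satisfy a uniform Neumann--Poincar\'e inequality. Indeed, after the thin parts of the half-collars are removed, they range over a compact family of connected surfaces. On a half-collar, with metric $dr^2+l^2\cosh^2r\,d\omega^2$, the vector field $\tanh r\,\partial_r$ has divergence $1$ and length at most $1$, and it vanishes on the geodesic. So the integral of $\phi^2$ over a thin part is at most $4\int|\nabla_g\phi|^2$ plus twice the integral of $\phi^2$ over its outer boundary. The latter is controlled by the trace inequality on the rest of the pants.

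Let $\phi_j$ be the average of $\phi$ on $\partial\mathbb B_j$. We deduce that $\phi_j$ differs from the mean of $\phi$ on $\mathcal P_j$ by $O(\|\nabla_g\phi\|_{L^2})$. The pants have equal areas, so $|\sum_j\phi_j|\les\|\nabla_g\phi\|_{L^2}$ whenever $\phi$ has mean zero. By duality, the circle averages $X_j$ of the GFF satisfy $\E[(\sum_jX_j)^2]\les1$.

On $\mathbb B_j$, write the GFF as a Dirichlet GFF plus an independent harmonic function $\mathfrak h_j$. Let $\mathbb B_j'$ be the concentric disc of radius $r_0/2$, and $\Omega_j=\sup_{\mathbb B_j'}|\mathfrak h_j-X_j|$. On mean-zero test functions supported in $\mathbb B_j$, the operator $G_g$ is dominated by the Neumann Green operator of $\mathbb B_j$. Hence the covariance of $\mathfrak h_j-X_j$ is dominated by that of a fixed Gaussian harmonic function. By Anderson's inequality, $\Omega_j$ has uniform Gaussian tails.

Let $\Y_j^D$ be the mass of $\mathbb B_j'$ for the chaos of the Dirichlet GFF. Its law does not depend on $g$, and it has all negative moments. Since
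\[
\Y_g(\M)^m\ge\prod_j\Y_g(\mathbb B_j')\ge e^{\be\sum_jX_j}\prod_je^{-\be\Omega_j}\Y_j^D,
\]
the lemma follows from H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:Pol}]
Let $\ell_j$ be the lengths of the simple closed geodesics shorter than $1$. By Wolpert's asymptotics \cite{Wol87} and the bound $\lambda_1\gtrsim\ell$ on the first eigenvalue \cite{SWY}, both $\log{\det}'\Delta_g$ and $\log Z_{\mathrm{Sel}}(2)$ are equal to
\[
-\frac{\pi^2}3\sum_j\ell_j^{-1}+O\big(\log(2+\ell^{-1})\big).
\]
With Lemma \ref{LEM:deg} and $c_M<1$, we obtain
\[
Ze^{-W}\les(2+\ell^{-1})^C\exp\Big(-\frac{\pi^2}6(1-c_M)\sum_j\ell_j^{-1}\Big)\les1 .
\]

Let $\T'$ be the quotient of $\T$ by a torsion-free subgroup of $\mathrm{Mod}$ of finite index. It is a connected manifold of finite volume, to which $\A$ descends. By Mumford's compactness theorem, the Lipschitz functions $\eta_\eps=1-\vartheta(\ell/\eps)$ have compact support in $\T'$. For small $\eps$, we have $|\nabla_\WP\ell|^2\les\eps$ on $\{\ell\le2\eps\}$ \cite{Wol08}, and this set has volume $O(\eps^2)$ \cite{Mir}. Thus $\eta_\eps\to1$ and
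\[
\int_{\T'}|\nabla_\WP\eta_\eps|^2Ze^{-W}d\tau\les\eps\longrightarrow0 .
\]
By the recurrence criterion \cite[Theorem 1.6.3]{FOT}, the diffusion on $\T'$ is recurrent, hence conservative. So is its lift $\tau$ to $\T$.

Theorem \ref{THM:main}(i) now shows that, with probability close to one for large $N$, the path $\tau_N$ exists on $[0,T]$ and stays in a large compact set. This removes the restriction on $\Phi$ and proves (i).

On $\T'$ the diffusion is conservative, has a smooth positive transition density, and has the finite invariant measure $Ze^{-W}d\tau$. By Doob's theorem, its law converges in total variation to the normalization of this measure. Part (ii) follows from Theorem \ref{THM:main}(ii) with $\Phi=1$ and $k=1$.
\end{proof}

\section{Proof of Theorem \ref{THM:clos}}\label{SEC:clos}

We now work without cut-off, so that $X$ is a GFF under $\E$. The first two bounds in \eqref{transfer} remain true for $\rho_g$. Set
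\[
\mathfrak m=\log^a(e-\Delta_g),\qquad J_i^\infty=-\tfrac12G_g\,D_i\Delta_g\in\Psi^0 .
\]
The identities \eqref{DC} and \eqref{symb} hold with $2\pi G_g$, $J_i^\infty$ and $1$ in place of $C_N$, $J_i$ and $\theta$. By \eqref{lift}, in the coordinates $H^{-2}\times\T$ we have $D_i\langle u,\phi\rangle=\langle u,Y_i\phi\rangle$.

\smallskip\noindent\textbf{Case 1: $a\le1$.} Let $\mathfrak s=\mathfrak m^{-1/2}\PP_N\in\bPsi^0$, and define
\[
E_i'=\tfrac12\mathfrak s\big(J_i^\infty+(J_i^\infty)^*\big)\mathfrak s,\qquad
\Upsilon_i'=\tfrac12\langle X,E_i'X\rangle-\pi\Tr(E_i'G_g),
\]
together with
\[
\Gamma_N'=\frac12\int_1^N\frac{dr}{r\log^a(e+r^2)} .
\]
Since $a\le1$, we have $\Gamma_N'\to\infty$. The computation in Lemma \ref{LEM:cov}(iii) gives $2\pi\Tr(E_i'J_j^\infty G_g)=\Gamma_N'\delta_{ij}+O(1)$. As in \eqref{DUps}, it follows that $\Upsilon_i'$ and $D_j\Upsilon_i'-\Gamma_N'\delta_{ij}$ are bounded in $L^2(\rho_g)$. The operators $\mathfrak m^{1/2}\mathfrak s$ and $J_i^\infty$ are bounded on $L^2(\M)$, so
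\[
\E\|\mathfrak m^{1/2}\nabla\Upsilon_i'\|_{L^2}^2\les\Tr(\mathfrak s\,G_g\,\mathfrak s)\les\Gamma_N' .
\]
For $f\in C_c^\infty(\T)$, the functions $f^N=f-(\Gamma_N')^{-1}\sum_if_i\Upsilon_i'$ therefore satisfy
\[
f^N\to f\quad\text{in }L^2(\brho),\qquad\En_a(f^N)\les1/\Gamma_N'\to0 .
\]
Each $f^N$ is quadratic in $u$ with a smooth kernel. By finite rank approximation and truncation, we may replace it with an element of $\Cy$ and keep both limits. A closed form is lower semicontinuous on $L^2(\brho)$, which proves (i). As $\En_a(f)>0$ for $f\ne0$, the form $\En_a$ is not closable.

\smallskip\noindent\textbf{Case 2: $a>1$.} We have $J_i^\infty G_g(J_i^\infty)^*\les(1-\Delta_g)^{-1}$ as operators. So Weyl's law gives
\begin{equation}\label{finite}
\E\|\mathfrak m^{-1/2}J_i^\infty X\|_{L^2}^2\les\sum_{k\ge2}\frac1{k\log^ak}<\infty,
\end{equation}
and the same bound holds under $\rho_g$.

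Let $F\in\Cy$ be supported over $\mathcal O$, and let $\phi\in C^\infty(\M)$. Integration by parts and Step 1 of the proof of Proposition \ref{PROP:key} give
\begin{align*}
\int\langle\phi,\nabla F\rangle\,d\brho_N&=\int F\,\langle\phi,\nabla S_N\rangle\,d\brho_N,\\
\int\big(D_iF-\langle J_iX,\nabla F\rangle\big)\,d\brho_N&=-\int F\big(R_i+e_i\log Z_N-e_iW+\dv e_i\big)\,d\brho_N .
\end{align*}
The factors multiplying $F$ on the right are bounded in $L^2(\brho_N)$, by the Gamma law of $\Theta_N(\M)$, by \eqref{keybd} and by Lemma \ref{LEM:Z}. We have $J_i^*\phi\to(J_i^\infty)^*\phi$ in $C^\infty(\M)$, and $\|u\|_{H^{-2}}$ has bounded moments. So Lemma \ref{LEM:rho} allows us to pass to the limit on the left. With $\mathcal D_i=D_i-\langle J_i^\infty X,\nabla\rangle$, we obtain
\begin{equation}\label{IBP}
\Big|\int\langle\phi,\nabla F\rangle\,d\brho\Big|+\Big|\int\mathcal D_iF\,d\brho\Big|\le C(\phi,\mathcal O)\,\|F\|_{L^2(\brho)}.
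\end{equation}

Suppose that $F_k\in\Cy$ and that, in $L^2(\brho)$, we have $F_k\to0$, $\mathfrak m^{1/2}\nabla F_k\to\zeta_0$ and $D_iF_k\to\zeta_i$. Apply \eqref{IBP} to $HF_k$, with $H\in\Cy$. The first bound gives $\int H\langle\mathfrak m^{-1/2}\phi,\zeta_0\rangle\,d\brho=0$, so $\zeta_0=0$. By \eqref{finite}, it follows that $H\langle J_i^\infty X,\nabla F_k\rangle\to0$ in $L^1(\brho)$. The second bound then gives $\int H\zeta_i\,d\brho=0$, so $\zeta_i=0$. Thus $\En_a$ is closable. By the chain rule, its closure is a strongly local Dirichlet form.

It remains to check quasi-regularity. The core $\Cy$ consists of continuous functions, and countably many of them separate points. Let $\NN'=\|u\|^2_{H^{-1}}$, for a fixed Hilbert norm in the coordinates $H^{-2}\times\T$. This function and its finite rank spectral truncations satisfy
\[
\|\mathfrak m^{1/2}\nabla\NN'\|_{L^2}^2+|D_i\NN'|\les\|u\|_{H^{-1/2}}^2,
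\]
and the right-hand side has all moments under $\rho_g$. Hence, for $F\in\Cy$, the functions $\vartheta(\NN'/k)F$ belong to the domain and converge to $F$ in the form norm. They have compact support in $\X$, so the form is quasi-regular. By \cite[Chapters IV--VI]{MR}, it is associated with a $\brho$-symmetric diffusion, and the bracket of the martingale part of $f(\tau)$ has rate $\kappa\sum_i(e_if)^2=\kappa|\nabla_\WP f|^2$. This proves (ii).\qed

\begin{thebibliography}{99}

\bibitem{Bus} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{Dav} F.~David, \emph{Conformal field theories coupled to 2-D gravity in the conformal gauge}, Mod. Phys. Lett. A 3 (1988).

\bibitem{DKRV} F.~David, A.~Kupiainen, R.~Rhodes, V.~Vargas, \emph{Liouville quantum gravity on the Riemann sphere}, Comm. Math. Phys. 342 (2016).

\bibitem{DRV} F.~David, R.~Rhodes, V.~Vargas, \emph{Liouville quantum gravity on complex tori}, J. Math. Phys. 57 (2016).

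\bibitem{DK} J.~Distler, H.~Kawai, \emph{Conformal field theory and 2D quantum gravity}, Nuclear Phys. B 321 (1989).

\bibitem{DS} J.~Dub\'edat, H.~Shen, \emph{Stochastic Ricci flow on compact surfaces}, Int. Math. Res. Not. (2022).

\bibitem{EM} D.~Ebin, J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. 92 (1970).

\bibitem{Elw} K.~D.~Elworthy, \emph{Stochastic differential equations on manifolds}, Cambridge University Press, 1982.

\bibitem{FOT} M.~Fukushima, Y.~Oshima, M.~Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., De Gruyter, 2011.

\bibitem{Gar} C.~Garban, \emph{Dynamical Liouville}, J. Funct. Anal. 278 (2020).

\bibitem{GRV} C.~Guillarmou, R.~Rhodes, V.~Vargas, \emph{Polyakov's formulation of $2d$ bosonic string theory}, Publ. Math. IH\'ES 130 (2019).

\bibitem{HKK} M.~Hoshino, H.~Kawabi, S.~Kusuoka, \emph{Stochastic quantization associated with the $\exp(\Phi)_2$-quantum field model driven by space-time white noise on the torus in the full $L^1$-regime}, Probab. Theory Related Fields 185 (2023).

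\bibitem{JS} R.~Jerrard, H.~M.~Soner, \emph{Dynamics of Ginzburg--Landau vortices}, Arch. Rational Mech. Anal. 142 (1998).

\bibitem{KV} C.~Kipnis, S.~R.~S.~Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

\bibitem{Kun} H.~Kunita, \emph{Stochastic flows and stochastic differential equations}, Cambridge University Press, 1990.

\bibitem{Wei} \emph{Langevin dynamics for weighted exponential models in the $L^1$ regime}, preprint, arXiv:2612.07704.

\bibitem{LZ} T.~Lyons, W.~Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).

\bibitem{MR} Z.-M.~Ma, M.~R\"ockner, \emph{Introduction to the theory of (non-symmetric) Dirichlet forms}, Springer, 1992.

\bibitem{Mil} E.~Milman, \emph{On the role of convexity in isoperimetry, spectral gap and concentration}, Invent. Math. 177 (2009).

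\bibitem{Mir} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem{ORTW} T.~Oh, T.~Robert, N.~Tzvetkov, Y.~Wang, \emph{Stochastic quantization of Liouville conformal field theory}, arXiv:2004.04194 (numbering as in the 2020 version).

\bibitem{ORW} T.~Oh, T.~Robert, Y.~Wang, \emph{On the parabolic and hyperbolic Liouville equations}, Comm. Math. Phys. 387 (2021).

\bibitem{PW} G.~Parisi, Y.-S.~Wu, \emph{Perturbation theory without gauge fixing}, Sci. Sinica 24 (1981).

\bibitem{Pol} A.~M.~Polyakov, \emph{Quantum geometry of bosonic strings}, Phys. Lett. B 103 (1981).

\bibitem{RV} R.~Rhodes, V.~Vargas, \emph{Gaussian multiplicative chaos and applications: a review}, Probab. Surv. 11 (2014).

\bibitem{RT} M.~Rupflin, P.~Topping, \emph{Flowing maps to minimal surfaces}, Amer. J. Math. 138 (2016).

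\bibitem{SWY} R.~Schoen, S.~Wolpert, S.-T.~Yau, \emph{Geometric bounds on the low eigenvalues of a compact surface}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem{Sha} A.~Shamov, \emph{On Gaussian multiplicative chaos}, J. Funct. Anal. 270 (2016).

\bibitem{SC} D.~Sivak, G.~Crooks, \emph{Thermodynamic metrics and optimal paths}, Phys. Rev. Lett. 108 (2012).

\bibitem{Str} R.~Strichartz, \emph{A functional calculus for elliptic pseudo-differential operators}, Amer. J. Math. 94 (1972).

\bibitem{Tay} M.~Taylor, \emph{Pseudodifferential operators}, Princeton University Press, 1981.

\bibitem{Tro} A.~Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\bibitem{Wol87} S.~Wolpert, \emph{Asymptotics of the spectrum and the Selberg zeta function on the space of Riemann surfaces}, Comm. Math. Phys. 112 (1987).

\bibitem{Wol08} S.~Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. 79 (2008).

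\end{thebibliography}

\end{document}
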